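\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\BM}{(\A_K)^{\mathrm{Br}}_\bullet}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sel}{Sel}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{The Brauer--Manin obstruction and quadratic points on modular curves $X_0(N)$}
\author{Claude}
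\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that the Brauer--Manin obstruction cuts out exactly the points of $X_0(N)$ over every quadratic field, for every sufficiently large composite $N$. We prove the same over a quadratic field of discriminant $D$ for the prime levels
$$p\gg \sqrt{|D|}\,(\log|D|)^{13},\qquad p\neq D,$$
provided that the field is not imaginary of class number one. No assumption is made on the Mordell--Weil group or the Tate--Shafarevich group of $J_0(N)$ over the field.

At these prime levels only the two cusps survive. This gives an effective bound, essentially the square root of the discriminant, for the prime degrees of isogenies over a quadratic field. It also shows that the corresponding Atkin--Lehner twists of $X_0(p)$ have empty Brauer--Manin set.
\end{abstract}

\maketitle

\section{Introduction}

The rational points on the curves $X_0(p)$ were determined by Mazur \cite{mazur}. Momose \cite{momose} proved that over a quadratic field which is not imaginary of class number one, only finitely many of these curves have a non-cuspidal point. For small $N$, the points on $X_0(N)$ over all quadratic fields have been found in a series of papers. This was completed up to genus $8$ by Ad\v zaga, Keller, Michaud-Jacobs, Najman, Ozman and Vukorepa \cite{AKMNOV}, whose main tool is the Mordell--Weil sieve.

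These computations raise two questions. The first is what the answer looks like for large $N$. The quadratic isogenies conjecture \cite[Conjecture~1.1]{AKMNOV} predicts that there are only cusps and CM points. \c Turca\c s \cite{turcas} has recently deduced this from the Bombieri--Lang conjecture, of which proofs have been announced by Alp\"oge and a collaborator, and by OpenAI.

The second question is whether sieving is capable of finding the answer. A sieve can only succeed if every collection of local points which is compatible with the Mordell--Weil group comes from a global point. A theorem about global points, such as the one just mentioned, says nothing about this. For a curve $X$ over a number field $K$, let $X(\A_K)_\bullet$ be the set of adelic points, with each archimedean factor replaced by its set of connected components. Let $X\BM$ be the subset orthogonal to the Brauer group of $X$. It contains every adelic point that passes the Mordell--Weil sieve at all finite sets of places. The following conjecture goes back to Scharaschkin and Skorobogatov, and in this form to Stoll \cite{stoll}.

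\begin{conj}\label{conj}
Every smooth projective curve $X$ of genus at least $2$ over a number field $K$ satisfies $X\BM=X(K)$.
\end{conj}

Stoll proved this when $X$ has a non-constant map to an abelian variety whose Mordell--Weil and Tate--Shafarevich groups over $K$ are finite. That covers $X_0(N)$ over $\Q$, but over a quadratic field such a map need not exist. For example, if $K$ has discriminant $D$ and quadratic character $\chi_D$, and $\chi_D(-p)=-1$, then $L(f/K,1)=0$ for every newform $f\in S_2(p)$. Our main result applies regardless.

\begin{thm}\label{main}
There is an effectively computable absolute constant $C$ such that the following holds for every quadratic field $K$, of discriminant $D$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $N>C$ is composite, then $X_0(N)\BM=X_0(N)(K)$.
\item Suppose that $K$ is not imaginary of class number one. If $p>C\sqrt{|D|}\,(\log|D|)^{13}$ is prime and $p\neq D$, then
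$$X_0(p)\BM=X_0(p)(K)=\{0,\infty\}.$$
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:isog}
Let $K$ be as in \textup{(b)}. If an elliptic curve over $K$ has a $K$-rational isogeny of prime degree $p$, then $p=D$ or $p\leq C\sqrt{|D|}\,(\log|D|)^{13}$.
\end{cor}

Let $X^D(p)/\Q$ be the twist of $X_0(p)$ by the involution $w_p$ and the field $K$. Its rational points parametrise $\Q$-curves of degree $p$ over $K$, and its local points were studied by Ozman \cite{ozman}.

\begin{cor}\label{cor:twist}
Under the hypotheses of \textup{(b)}, the Brauer--Manin set of $X^D(p)$ over $\Q$ is empty.
\end{cor}

Momose's theorem was made explicit by David \cite{david}, Larson and Vaintrob \cite{LV} and Banwait \cite{banwait}, partly under the Generalised Riemann Hypothesis. Their bounds are at least exponential in the class number. On the other hand, Alp\"oge has announced a very large explicit bound for non-CM curves that does not depend on $D$ (see \cite[\S1.4]{turcas}). That result would subsume Corollary~\ref{cor:isog}, but not Theorem~\ref{main} or Corollary~\ref{cor:twist}.

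We use neither that announcement nor the Bombieri--Lang conjecture, and we do not prove the quadratic isogenies conjecture. We also leave Conjecture~\ref{conj} open at the prime levels excluded in (b). Part (b) relies on the recent theorem that Dirichlet $L$-functions have a zero-free half-plane (Theorem~\ref{qrh}), while part (a) uses only older results.

The proof combines three methods:
\begin{itemize}
\item taking traces from $K$ to $\Q$,
\item descent along the Shimura cover,
\item counting traces of Frobenius.
\end{itemize}
The first (Section~\ref{sec:trace}) lets us use a quotient of $J_0(N)$ that has rank $0$ only over $\Q$. It needs a certain map from $X_0(N)^2$ to have finite fibres, and we study these fibres in Section~\ref{sec:fibres}. This settles composite levels, but at prime level one fibre is infinite. The second method (Section~\ref{sec:descent}) attaches a character of the ideals of $K$ to each remaining adelic point. The third (Section~\ref{sec:count}) is the most involved, and shows that this character cannot exist. The earlier bounds come from raising one prime ideal to a principal power. We instead use all the primes of norm up to almost $p^2$. In each ideal class their traces of Frobenius lie on a cone modulo $p$, and the Hasse bound leaves too little room on these cones.

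\section{The rank zero quotient and its fibres}\label{sec:fibres}

In this section we determine the curves in $X_0(N)^2$ on which the sum map to the rank zero quotient of $J_0(N)$ is constant. For prime level this map was studied by Parent \cite{parent}, assuming Brumer's conjecture on the dimension of the quotient. Throughout the paper, `large' means larger than an effectively computable absolute constant, and all implied constants are effective and absolute.

\subsection{The rank zero quotient}

We identify $S_2(N)$ with the space of holomorphic differentials on $X=X_0(N)$. It is spanned by the forms $f(d\tau)$, where $f$ is a newform of level $M$ and $dM\mid N$. Write $S_2(N)=S_N\oplus S_N'$, where $S_N$ is spanned by those with $L(f,1)\neq0$ and $S_N'$ by the others. Both summands are stable under the Atkin--Lehner involutions and the Hecke operators prime to $N$. The functional $\mathbf e\colon\omega\mapsto\int_0^\infty\omega$ vanishes on $S_N'$.

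Let $A_N/\Q$ be the quotient of $J_0(N)$ with connected kernel and cotangent space $S_N$. By Kolyvagin and Logach\"ev \cite{KL}, together with \cite{BFH,MM}, both $A_N(\Q)$ and the Tate--Shafarevich group of $A_N/\Q$ are finite. We consider the map
$$s_N\colon X\times X\to A_N,\qquad (x,y)\mapsto[x+y-2\infty].$$
An irreducible complex curve $\Gamma\subset X\times X$ is \emph{contracted} if $s_N$ is constant on it. Equivalently,
\begin{equation}\label{eq:contr}
\pr_1^*\omega+\pr_2^*\omega=0\ \text{ on }\Gamma,\quad\text{for all }\omega\in S_N.
\end{equation}
If $S_N\neq0$, a contracted curve maps onto both factors.

We use Abramovich's theorem \cite{abramovich} that the complex gonality of $X_0(N)$ is at least $\frac7{800}$ times the index of $\Gamma_0(N)$ in $\mathrm{SL}_2(\Z)$.

\begin{lem}\label{lem:dim}
If $N$ is odd and large, then $\dim S_N\geq200$ and $T_2$ is not a scalar on $S_N$.
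\end{lem}

\begin{proof}
Let $P\in\Z[t]$ satisfy $P(T_2)=0$ on $S_N$ and $P(3)\neq0$. Then $P(T_2)\mathbf e=0$. Since the cusps $1/2$ and $0$ are equivalent, $(T_2-3)\mathbf e\in H_1(X,\Z)$. Hence $P(3)\mathbf e\in H_1(X,\Z)$. By Abel's theorem $P(3)(0-\infty)$ is principal, so the gonality of $X$ is at most $|P(3)|$.

The eigenvalues of $T_2$ lie in $[-2\sqrt2,2\sqrt2]$. Taking $P$ to be the characteristic polynomial, we see that the gonality is at most $6^{\dim S_N}$. If $T_2$ is a scalar on $S_N$, this scalar is an integer, and the gonality is at most $5$. Both claims now follow from Abramovich's theorem.
\end{proof}

The next lemma is Kamienny's formal immersion criterion \cite{kamienny} in characteristic $0$.

\begin{lem}\label{lem:immersion}
If $N$ is large, and is odd or a power of $2$, then $S_N$ contains a differential that does not vanish at $\infty$, and no contracted curve passes through $(\infty,\infty)$.
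\end{lem}

\begin{proof}
The space $S_N$ contains two differentials whose primitives at $\infty$ have the form $F_1=q+O(q^2)$ and $F_2=q^2+O(q^3)$. For odd $N$ this holds because $S_N$ contains two newforms with different coefficients of $q^2$, by Lemma~\ref{lem:dim}. For a power of $2$ we use $f(\tau)$ and $f(2\tau)$, with $f$ the newform of level $32$.

On a branch $(q_1,q_2)$ of a contracted curve through $(\infty,\infty)$ we have $F_i(q_1)+F_i(q_2)=0$. For $i=1$ this gives $q_2=-q_1+O(q_1^2)$. For $i=2$ it then gives $2q_1^2+O(q_1^3)=0$, which is impossible.
\end{proof}

\subsection{Prime level}

We play the Hecke operators against the gonality, as Kenku and Momose \cite{KM} did for automorphisms of $X_0(N)$.

\begin{prop}\label{prop:primefibre}
If $p$ is a large prime, the only contracted curve in $X_0(p)^2$ is the graph of $w_p$. In particular, every fibre of $s_p$ other than the one above $[0-\infty]$ is finite.
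\end{prop}

\begin{proof}
By the functional equation, $w_p=-1$ on $S_p$. So the graph of $w_p$ is contracted, to the point $s_p(\infty,0)=[0-\infty]$.

Let $\Gamma$ be any contracted curve, let $n=\dim S_p\geq200$, and let $g$ be the genus of $X$. The morphism $\varphi\colon X\to\mathbb P^{n-1}$ defined by $S_p$ has non-degenerate image, so its degree $m$ onto this image satisfies
$$m\leq\frac{2g-2}{n-1}\leq\frac{p+1}{6\cdot199}.$$
Thus $6m$ is less than the gonality of $X$. By \eqref{eq:contr} we have $\varphi\circ\pr_1=\varphi\circ\pr_2$ on $\Gamma$. Viewed as a correspondence, $\Gamma$ therefore sends a point $x$ to an effective divisor $\Gamma x$ of degree at most $m$.

The endomorphism ring of $J_0(p)_\C$ is commutative \cite{ribet}. Hence for any $x,x'\in X(\C)$,
$$T_2\Gamma x+\Gamma T_2x'\sim\Gamma T_2x+T_2\Gamma x'.$$
These effective divisors have degree at most $6m$, so they are equal. The divisor $T_2\Gamma x-\Gamma T_2x$ is thus independent of $x$. A given point lies in its support for only finitely many $x$, so it is zero.

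As $T_2\infty=3\infty$, the support of $\Gamma\infty$ is a finite set stable under $T_2$. It consists of cusps, because an elliptic curve is $2$-power isogenous to infinitely many non-isomorphic curves. By Lemma~\ref{lem:immersion} we obtain $(\infty,0)\in\Gamma$. Some differential in $S_p$ does not vanish at $\infty$, so near $(\infty,0)$ the fibre of $s_p$ lies in a smooth analytic curve. This curve contains branches of both $\Gamma$ and the graph of $w_p$, which therefore coincide.
\end{proof}

\subsection{Composite level}

\begin{prop}\label{prop:compfibre}
Every large composite $N$ has a divisor $M$ such that all fibres of $s_M$ are finite.
\end{prop}

\begin{proof}
Fix $p_0\geq300$ such that Proposition~\ref{prop:primefibre} holds for $p\geq p_0$. By \eqref{eq:contr}, if $\pi$ is a degeneracy map between two levels, then $\pi\times\pi$ sends contracted curves to contracted curves. In each case below we choose $M$ and suppose that $\Gamma\subset X_0(M)^2$ is contracted.

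\smallskip\noindent\emph{Case 1: $N$ has a prime factor $p\geq p_0$.}
Take $M=pr$, where $r$ is a prime dividing $N/p$. Let $(x,y)\in\Gamma$, with $x$ neither a cusp nor a CM point. Then $\pi(y)=w_p\pi(x)$ for both degeneracy maps $\pi\colon X_0(M)\to X_0(p)$.

Suppose that $r=p$. Write $x$ and $y$ as chains of $p$-isogenies $E_0\to E_1\to E_2$ and $E_0'\to E_1'\to E_2'$. The two equalities give $E_1'\cong E_0$ and $E_1'\cong E_2$. So $E_0$ has a cyclic endomorphism of degree $p^2$, a contradiction.

Suppose that $r\neq p$. Write $x=(E,C_p,C_r)$ and $y=(E',C_p',C_r')$. Then $(E',C_p')\cong w_p(E,C_p)$ and $E'/C_r'\cong E/(C_p+C_r)$. A subgroup of order $r$ of a non-CM curve is determined by the isomorphism class of the quotient, so $y=w_px$. Hence $w_p=-1$ on $S_M$. The $w_p$-invariant forms then lie in $S_M'$, and $\mathbf e$ vanishes on them. The images of $0$ and $\infty$ on $X_0(M)/w_p$ are therefore linearly equivalent. They are distinct, so this quotient is rational, which contradicts the bound on the gonality of $X_0(M)$.

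\smallskip\noindent\emph{Case 2: all prime factors of $N$ are less than $p_0$.}
Then $N$ has a divisor $M=\ell^k$ with $\ell<p_0$ prime and $k$ as large as we wish. Fix $j$ such that Lemma~\ref{lem:immersion} applies to $\ell^j$, and fix $\omega\in S_{\ell^j}$ not vanishing at $\infty$. For $0\leq i\leq k-j$, let $\pi_i\colon X_0(\ell^k)\to X_0(\ell^j)$ be induced by $\tau\mapsto\ell^i\tau$. Let $e_i(z)$ be its ramification index at $z$, and put
$$\rho_i(z)=1+\ord_z\pi_i^*\omega=e_i(z)\,\bigl(1+\ord_{\pi_i(z)}\omega\bigr).$$
Then $\rho_i(\infty)=\ell^i$. Choose a point $(\infty,z)\in\Gamma$. Comparing orders of vanishing in \eqref{eq:contr} along a branch through this point, we find that
\begin{equation}\label{eq:orders}
\rho_i(z)=\ell^i\rho_0(z)\qquad(0\leq i\leq k-j).
\end{equation}
If $z$ is not a cusp, then $e_i(z)\leq3$, and \eqref{eq:orders} fails for $k$ large. So $z$ is a cusp, represented by a reduced fraction $u/\ell^c$. Lemma~\ref{lem:immersion} gives $\pi_0(z)\neq\infty$, so $c<j$. For $i\geq j$ we then have $\pi_i(z)=0$ and $e_i(z)=W\ell^{2c-i-j}$, where $W$ is the width of $z$. Hence $\rho_{j+1}(z)=\rho_j(z)/\ell$, which contradicts \eqref{eq:orders}.
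\end{proof}

\section{Cutting out quadratic points}

In this section we first collect the known results that we need. We then describe our three methods and deduce Theorem~\ref{main}. From now on $K$ is a quadratic field of discriminant $D$, and $\Delta=|D|$. We write $\sigma$, or a bar, for its non-trivial automorphism.

\subsection{Overview of known results and methods}

The following results of Stoll interpret the Brauer--Manin set in terms of descent. For an abelian variety $A/K$ we write $\widehat{\Sel}(K,A)$ for the inverse limit of the $n$-Selmer groups.

\begin{thm}[{\cite[\S\S6--8]{stoll}}]\label{stoll}
Let $X/K$ be a smooth projective curve of positive genus with a rational point $\infty$ and Jacobian $J$. Let $y=(y_v)_v\in X\BM$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every torsor over $X$ under a finite commutative $K$-group $G$, the classes of the fibres above the $y_v$ are the restrictions of one class in $H^1(K,G)$. In particular, $([y_v-\infty])_v$ comes from $\widehat{\Sel}(K,J)$.
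\item If there is a finite subscheme $Z\subset X$ with $y_v\in Z(K_v)$ for all finite $v$, then $y\in X(K)$.
\end{enumerate}
\end{thm}

For prime levels we need two results on primes.

\begin{thm}[{\cite[Theorem~1.1]{qrh}; see also \cite[Corollary~14.1]{liu}}]\label{qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{thm}

\begin{thm}[{\cite{weiss,TZ}}]\label{linnik}
There is an effective absolute constant $c\geq5$ such that, for $x\geq\Delta^c$, each ideal class of $K$ contains at least $\Delta^{-c}x/\log x$ prime ideals of norm at most $x$.
\end{thm}

Theorem~\ref{qrh} enters only through the next lemma.

\begin{lem}\label{lem:primes}
Let $p$ be a large prime with $\Delta\leq p^2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some odd prime $r\leq p^{1/100}$ is inert in $K$.
\item If $D\neq p$ and $p\leq Y\leq p^2$, there are $\gg Y/\log p$ primes $\ell\leq Y$ that split in $K$ and satisfy $\left(\frac{-\ell}p\right)=-1$.
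\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{qrh} and the explicit formula, $\sum_{\ell\leq x}\chi(\ell)\log\ell\ll x^{7/8}\log^2(mx)$ for every non-principal character $\chi$ modulo $m$. This gives (i). For (ii), expand $(1+\chi_D(\ell))(1-(\frac{-\ell}p))$. The three non-constant terms involve non-principal characters unless $D=\pm p$. If $D=-p$, then $p\equiv3\pmod4$ and the product equals $2(1+\chi_D(\ell))$ for $\ell\neq p$.
\end{proof}

Table~\ref{tab} shows which points each method deals with. The term `balanced' is defined in Section~\ref{sec:descent}.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Method & Adelic points treated & Result\\
\midrule
Taking traces & composite level & Proposition~\ref{propA}\\
Descent along the Shimura cover & prime level, character not balanced & Proposition~\ref{propB}\\
Counting traces of Frobenius & prime level, balanced character & Proposition~\ref{propC}\\
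\bottomrule
\end{tabular}
\medskip
\caption{The three steps of the proof.}\label{tab}
\end{table}

\subsection{Taking traces}\label{sec:trace}

Our goal here is part (a) of Theorem~\ref{main}.

\begin{prop}\label{propA}
If $N$ is large and composite, then $X_0(N)\BM=X_0(N)(K)$.
\end{prop}

For an adelic point $y$ and a finite place $v$, let $y_v'\in X_0(N)(K_v)$ be the image of $y_{\sigma v}$ under the isomorphism $K_{\sigma v}\to K_v$ induced by $\sigma$.

\begin{lem}\label{lem:trace}
Suppose that $A_N\neq0$ and let $y\in X_0(N)\BM$. There is a point $t(y)\in A_N(\Q)$ such that $s_N(y_v,y_v')=t(y)$ for all finite $v$. If the fibre of $s_N$ above $t(y)$ is finite, then $y\in X_0(N)(K)$.
\end{lem}

\begin{proof}
By Theorem~\ref{stoll}(i), the images of the $y_v$ in $A_N$ come from an element of $\widehat{\Sel}(K,A_N)$. Under the Kummer maps, corestriction corresponds to the trace on points. So the corestriction of this element lies in $\widehat{\Sel}(\Q,A_N)$, and its component at the prime below $v$ is $s_N(y_v,y_v')$. The Mordell--Weil and Tate--Shafarevich groups of $A_N/\Q$ are finite, so $\widehat{\Sel}(\Q,A_N)=A_N(\Q)$. This gives $t(y)$. For the second claim, apply Theorem~\ref{stoll}(ii) to the first projection of the fibre.
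\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
Let $y\in X_0(N)\BM$, and let $M$ be as in Proposition~\ref{prop:compfibre}. The image of $y$ lies in $X_0(M)\BM$, so by Lemma~\ref{lem:trace} it is a point $z\in X_0(M)(K)$. Now apply Theorem~\ref{stoll}(ii) to the preimage of $z$ in $X_0(N)$.
\end{proof}

\subsection{Descent along the Shimura cover}\label{sec:descent}

Let $p$ be a large prime, and fix a prime $\fp$ of $K$ above it. Let $\mu$ be a homomorphism from the group of fractional ideals coprime to $p$ to $\F_p^\times$. We call $\mu$ \emph{admissible of signature $(e,e')$}, where $0\leq e,e'\leq12$, if
\begin{equation}\label{eq:signature}
\mu(\alpha\OK)\equiv\alpha^e\bar\alpha^{e'}\pmod\fp\qquad\text{for all $\alpha\in K^\times$ coprime to $p$,}
\end{equation}
and each prime $\fl\nmid p$ satisfies one of the following two conditions.
\begin{itemize}
\item[(M)] $\mu(\fl)\in\{1,(\Nm\fl)^{12}\}$.
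\item[(G)] $\mu(\fl)=b^{12}$, where $b\in\F_p^\times$ satisfies $b^2-ab+\Nm\fl=0$ for an integer $a$ with $|a|\leq2\sqrt{\Nm\fl}$.
\end{itemize}
We call $\mu$ \emph{balanced} if it is admissible with $e+e'=12$. In this subsection we prove the following.

\begin{prop}\label{propB}
Let $p$ be a large prime with $\Delta\leq p^2$. If $X_0(p)\BM\neq\{0,\infty\}$, then there is a balanced character.
\end{prop}

We recall the local properties of isogeny characters, which are due to Mazur, Momose and David; see \cite[\S1]{david} and \cite[Proposition~3.1]{BDexplicit}. Let $E/K_v$ have a rational subgroup of order $p$, on which Galois acts through $\lambda$. If $v\nmid p$ is finite, then $\lambda^{12}$ is unramified. Its value at Frobenius is as in (M) if $E$ has potentially multiplicative reduction, and as in (G) otherwise. If $v\mid p$ has ramification index $e_v$, then on inertia $\lambda^{12}$ is the $a_v$-th power of the fundamental character of level one, with $0\leq a_v\leq12e_v$.

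\begin{lem}\label{lem:character}
Each $y\in X_0(p)\BM$ gives rise to an admissible character $\mu$. Condition \textup{(M)} holds at $v\nmid p$ if $y_v$ reduces to a cusp, and \textup{(G)} holds otherwise. If $y$ is a non-cuspidal $K$-rational point, then $\mu$ is the twelfth power of its isogeny character.
\end{lem}

\begin{proof}
The Shimura cover of $X_0(p)$ is the quotient of $X_1(p)$ by the diamond operators $\langle a\rangle$ with $a^{12}=1$. It is \'etale \cite[II.2]{eisenstein}, and $\langle a\rangle\mapsto a^{12}$ identifies its group with $(\F_p^\times)^{12}$. The class of the fibre above a non-cuspidal point is the twelfth power of the isogeny character. By Theorem~\ref{stoll}(i), there is a character $\mu$ of $\mathrm{Gal}(\overline K/K)$ that restricts at each $v$ to the class of the fibre above $y_v$. It is unique by Chebotarev's theorem, which proves the last claim.

The class of the fibre is locally constant on $X_0(p)(K_v)$. So we may replace each $y_v$ by a nearby non-cuspidal point with the same reduction, and the local properties above apply to $\mu$. Also $\mu$ is trivial at the real places. Hence $\mu$ defines a character of the ideals coprime to $p$, with (M) and (G) as stated. As in \cite[Proposition~3.4]{BDexplicit}, Artin reciprocity gives
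$$\mu(\alpha\OK)=\prod_{v\mid p}\Nm_{\F_v/\F_p}(\alpha\bmod v)^{a_v}.$$
This has the form \eqref{eq:signature}, whether $p$ is split, inert or ramified.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}]
Let $y\in X_0(p)\BM$, and suppose that its character has signature $(e,e')$ with $s=e+e'\neq12$. We show that $y$ is a cusp. Let $r$ be as in Lemma~\ref{lem:primes}(i) and let $v$ be the place above it. By \eqref{eq:signature}, $\mu(r\OK)=r^s$.

Suppose that (G) holds at $v$. The roots $\beta,\beta'\in\C$ of $t^2-at+r^2$ have absolute value $r$. The integer $(r^s-\beta^{12})(r^s-\beta'^{12})$ is divisible by $p$, and it is non-zero since $s\neq12$. Its absolute value is at most $4r^{48}<p$, a contradiction. So $y_v$ reduces to a cusp $z$, and (M) holds. As $r^{24}<p$, we get $s\in\{0,24\}$.

The points $t(y)$ and $s_p(z,z)$ of the finite group $A_p(\Q)$ agree modulo $r$. Reduction modulo an odd prime of good reduction is injective on this group, so $t(y)\in\{0,2[0-\infty]\}$. The class $[0-\infty]$ is non-zero in Mazur's Eisenstein quotient, which is a quotient of $A_p$ \cite{eisenstein,merel}. Hence $t(y)\neq[0-\infty]$. By Proposition~\ref{prop:primefibre} and Lemma~\ref{lem:trace}, $y\in X_0(p)(K)$.

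If $y$ is not a cusp, then the corresponding isogeny or its dual has signature $(0,0)$. Banwait and Derickx \cite[Theorem~1.4]{BDuniform} proved that over a quadratic field this forces $p\leq73$.
\end{proof}

\subsection{Counting traces of Frobenius}\label{sec:count}

It remains to prove the following.

\begin{prop}\label{propC}
Suppose that $K$ is not imaginary of class number one. Let $p\neq D$ be a large prime with $\sqrt\Delta\leq p/(\log p)^{13}$. Then there is no balanced character.
\end{prop}

The proof has two stages.
\begin{enumerate}[label=(\Roman*)]
\item We write the primes of $K$ as vectors in plane lattices. We show that, for almost all of them, the integer $a$ in (G) is a linear function of the vector, of a very restricted kind.
\item We show that such linear functions cannot account for almost all primes.
\end{enumerate}

\subsubsection*{Ideals as lattice points}
Fix an integral ideal $\fa$ coprime to $p$ in each ideal class. If $K$ is real, let $R_K$ be its regulator and let $u$ run over the integers in $[0,2R_K)$. If $K$ is imaginary, let $u=0$. We call a pair $(\fa,u)$ a \emph{cell}. By the class number formula there are $O(\sqrt\Delta\log\Delta)$ cells. Let $\iota_1,\iota_2$ be the embeddings of $K$ in $\C$. For a given cell and $\alpha\in\fa^{-1}$, put
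$$Q(\alpha)=\alpha\bar\alpha\Nm\fa,\qquad
\|\alpha\|^2=\tfrac12\bigl(\exp(u)|\iota_1\alpha|^2+\exp(-u)|\iota_2\alpha|^2\bigr)\Nm\fa .$$
Then $Q$ is an integral quadratic form of discriminant $D$, and $\fa^{-1}$ is a Euclidean lattice of covolume $\sqrt\Delta/2$. A non-zero $\alpha$ \emph{represents} the integral ideal $\alpha\fa$, of norm $|Q(\alpha)|$. We have
$$\|\alpha\|^2=|Q(\alpha)|\cosh\bigl(u-\log|\iota_2\alpha/\iota_1\alpha|\bigr).$$
For real $K$, multiplying $\alpha$ by units changes the logarithm by the multiples of $2R_K$. This gives two facts, which are clear for imaginary $K$.
\begin{itemize}
\item[(C1)] Each integral ideal $\fb$ is represented in some cell by a vector with $\|\alpha\|^2\leq2\Nm\fb$.
\item[(C2)] For $W\geq2$, each ideal is represented by a vector of length at most $W$ in $O(\log W)$ cells.
\end{itemize}
In each cell we fix a reduced basis $v_1,v_2$. It satisfies
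\begin{equation}\label{eq:basis}
1\leq\|v_1\|\leq\|v_2\|,\qquad \tfrac12\sqrt\Delta\leq\|v_1\|\|v_2\|\leq\sqrt\Delta,\qquad
\|x_1v_1+x_2v_2\|\geq\tfrac{\sqrt3}2|x_i|\|v_i\|.
\end{equation}

\subsubsection*{Stage \textup{(I)}}
We need two lemmas. The first is proved by the usual completion of sums. We call a linear form over $\overline\F_p$ \emph{rational} if it is proportional to one over $\F_p$.

\begin{lem}\label{lem:box}
Let $1\leq B_1,B_2,B_3\leq p$, and let $\mathcal B=\{x\in\Z^3:|x_i|\leq B_i\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A non-zero ternary form over $\overline\F_p$ of degree at most $12$ with no rational linear factor vanishes at $O(B_1B_2B_3/p+p)$ points of $\mathcal B$.
\item Let $S\subset\F_p^3$ be a plane through the origin. Then either $O(B_1B_2B_3/p)$ points of $\mathcal B$ reduce into $S$, or $S$ has an equation $t\cdot x\equiv0$ with $t\in\Z^3$ and $|t_i|\leq p/(4B_i)$. In the second case, $t\cdot x=0$ in $\Z$ for each $x\in\mathcal B$ that reduces into $S$.
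\end{enumerate}
\end{lem}

\begin{proof}
Fix a Schwartz function $\phi\geq0$ with $\phi\geq1$ on $[-1,1]$ and $\widehat\phi$ supported in $[-\frac14,\frac14]$. For $S\subset\F_p^3$ put $\widehat S(t)=\sum_{x\in S}\exp(2\pi i\,t\cdot x/p)$. Applying Poisson summation to $\prod_i\phi(x_i/B_i)$, we see that the number of points of $\mathcal B$ reducing into $S$ is
$$\ll\frac{B_1B_2B_3}{p^3}\sum_{|t_i|\leq p/(4B_i)}|\widehat S(t)|.$$
The sum has $O(p^3/(B_1B_2B_3))$ terms, and only $t=0$ is zero modulo $p$.

In (i), the zero set $S$ is a union of lines through the origin, and each plane contains at most $12$ of them. So there are at most $12(p+1)$ lines. It follows that $\widehat S(0)\ll p^2$, and that $\widehat S(t)\ll p$ for the other $t$.

In (ii), $\widehat S(t)=p^2$ if $t$ is orthogonal to $S$, and $\widehat S(t)=0$ otherwise. This gives the alternative. The last claim holds because $|t\cdot x|\leq3p/4$.
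\end{proof}

Define $P,U\in\Z[a,n]$ by
$$P(b+b',bb')=b^{12}+b'^{12},\qquad U(b+b',bb')=\frac{b^{12}-b'^{12}}{b-b'}.$$
If $\zeta\in\overline\F_p$ is a primitive twelfth root of unity and $\kappa_j=2+\zeta^j+\zeta^{-j}$, then
\begin{equation}\label{eq:dickson}
P^2-4n^{12}=(a^2-4n)U^2,\qquad U=a\prod_{j=1}^5(a^2-\kappa_jn),\qquad \kappa_1\cdots\kappa_5\neq0.
\end{equation}

Suppose from now on that $\mu$ is balanced, of signature $(e,12-e)$. Fix a cell and a sign $\varepsilon=\pm1$. For $\alpha=x_1v_1+x_2v_2$, let $\xi$ and $\eta$ be the reductions of $\alpha$ and $\bar\alpha$ modulo $\fp$. These are linear forms in $x_1,x_2$ over $\overline\F_p$. Define the forms
$$n=\varepsilon(\Nm\fa)\,\xi\eta,\qquad m=\mu(\fa)\,\xi^e\eta^{12-e},\qquad m'=\mu(\fa)^{-1}(\Nm\fa)^{12}\,\xi^{12-e}\eta^e .$$
Then $n$ is the reduction of $\varepsilon Q$, and $mm'=n^{12}$. Put
$$F(x_1,x_2,x_3)=P(x_3,n)-m-m'.$$
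This form has degree $12$ and is monic in $x_3$.

\begin{lem}\label{lem:factors}
Suppose that $x_3-H(x_1,x_2)$ is a linear factor of $F$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H\neq0$, then the binary quadratic form $H^2-4n$ has discriminant $0$.
\item If $p\nmid D$, then $H=0$ if and only if $e=6$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $P(H,n)=m+m'$, so \eqref{eq:dickson} gives
$$(H^2-4n)\,U(H,n)^2=(m-m')^2.$$
If $U(H,n)\neq0$, then $H^2-4n$ is a square over $\overline\F_p$. If $U(H,n)=0$ and $H\neq0$, then $n=H^2/\kappa_j$ for some $j$, and again $H^2-4n$ is a square. This proves (i).

If $p\nmid D$, then $\xi$ and $\eta$ are linearly independent. If $H=0$, then $U(H,n)=0$, so $m=m'$ and $e=6$. Conversely, if $e=6$, then $n$ divides $P(H,n)$, and hence divides $H^{12}$. So both $\xi$ and $\eta$ divide $H$, and $H=0$.
\end{proof}

The next lemma completes Stage (I). Determinants are taken in the basis $v_1,v_2$.

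\begin{lem}\label{lem:structure}
Let $R\geq8$ and $Y=p^2/R^2$, and suppose that $\Delta\leq Y$. Consider the primes $\fl$ of $K$ whose norm is a prime $\ell\leq Y$ different from $p$. Represent each of them by a vector $\alpha$ as in \textup{(C1)}, and write $Q(\alpha)=\varepsilon\ell$. With
$$O\bigl((Y/R+p\sqrt\Delta)\log p\bigr)$$
exceptions, $\fl$ satisfies \textup{(G)} with an integer $a$ for which one of the following holds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item We have $a=0$, and so $-\ell$ is a square modulo $p$.
\item There are an integer $1\leq k\leq R$ and a non-zero vector $\gamma$ in the same cell as $\alpha$ such that
$$\|\gamma\|\leq R\sqrt\Delta,\qquad \varepsilon Q(\gamma)+k^2D\equiv0\pmod p,\qquad \det(\alpha,\gamma)=\pm ka.$$
\end{enumerate}
If $p\nmid D$, we may assume that \textup{(1)} holds when $e=6$, and that \textup{(2)} holds when $e\neq6$.
\end{lem}

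\begin{proof}
Fix a cell and a sign $\varepsilon$. It is enough to show that they contribute $O(Y/(R\sqrt\Delta)+p)$ exceptions. Put $B_3=2\sqrt Y=2p/R$ and $B_i=B_3/\|v_i\|$ for $i=1,2$. By \eqref{eq:basis},
$$2\leq B_2\leq B_1\leq B_3\leq p/4,\qquad B_1B_2B_3/p\ll Y/(R\sqrt\Delta),$$
and the coordinates of $\alpha$ satisfy $|x_i|\leq B_i$. By \eqref{eq:signature} we have $m(x_1,x_2)=\mu(\fl)$, and also $n(x_1,x_2)=\ell$ in $\F_p$.

If $\fl$ satisfies (M), then $(x_1,x_2)$ is a zero of $(m-1)(m'-1)$. This is a non-zero polynomial of degree at most $24$, so there are $O(p)$ such primes.

If $\fl$ satisfies (G), put $b'=\ell/b$. Then $a\equiv b+b'$, while $m$ and $m'$ take the values $b^{12}$ and $b'^{12}$. So $(x_1,x_2,a)$ is a zero of $F$ in $\mathcal B$. We apply Lemma~\ref{lem:box}(i) to the quotient of $F$ by all its rational linear factors. With an acceptable number of exceptions, we get $a\equiv H(x_1,x_2)$ for one of the at most $12$ factors $x_3-H$ defined over $\F_p$. If $H=0$, then $a=0$ and $b^2=-\ell$, which is (1).

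Suppose that $H\neq0$. By Lemma~\ref{lem:box}(ii), again with an acceptable number of exceptions, there are integers $t_1,t_2,k$ with
$$1\leq k\leq R/8,\qquad |t_i|\leq R\|v_i\|/8,\qquad ka=t_1x_1+t_2x_2,$$
such that the form $t_1x_1+t_2x_2$ reduces to $kH$. Put $\gamma=t_2v_1-t_1v_2$. This vector is non-zero, has length at most $R\sqrt\Delta$, and satisfies $\det(\alpha,\gamma)=-ka$. The form $(t_1x_1+t_2x_2)^2-4\varepsilon k^2Q$ has discriminant
$$16k^2\bigl(\varepsilon Q(\gamma)+k^2D\bigr),$$
which is divisible by $p$ by Lemma~\ref{lem:factors}(i). So (2) holds. The last claim follows from Lemma~\ref{lem:factors}(ii).
\end{proof}

\subsubsection*{Stage \textup{(II)}}
When $\Delta$ is large we show that few cells contain a vector $\gamma$ as in (2). When $\Delta$ is small, the congruence in (2) becomes an equality.

\begin{proof}[Proof of Proposition~\ref{propC}]
Let $\delta=1/(20c)\leq1/100$, with $c$ as in Theorem~\ref{linnik}.

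\smallskip\noindent\emph{Case 1: $\Delta\geq p^\delta$.}
We apply Lemma~\ref{lem:structure} with $R=(\log p)^3$. There are $O(Y/(\log p)^2)$ exceptions. We claim that the number of primes satisfying (2) obeys the same bound.

A vector $\gamma$ as in (2) represents an ideal whose norm is at most $x=R^2\Delta$ and is congruent to $\pm k^2D$ modulo $p$. The number of ideals of norm $j$ is at most the number $d(j)$ of divisors of $j$. For every residue class $j_0$,
\begin{equation}\label{eq:divisor}
\sum_{j\leq x,\ j\equiv j_0\ (p)}d(j)\ll\frac{\sqrt\Delta}{(\log p)^6}.
\end{equation}
Indeed, if $x\geq p^{3/2}$, the sum is $O((x/p)\log p)$. This is Shiu's bound \cite{shiu} when $p\nmid j_0$, and follows from $d(pj)\leq2d(j)$ otherwise. Then \eqref{eq:divisor} holds because $\sqrt\Delta\leq p/(\log p)^{13}$. If $x<p^{3/2}$, then $x/p\leq R\sqrt\Delta\,p^{-1/4}$ and $1\leq\sqrt\Delta\,p^{-\delta/2}$, so \eqref{eq:divisor} follows from the bound $d(j)\ll p^{\delta/4}$.

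There are at most $2R$ residue classes to consider, so there are $O(\sqrt\Delta/(\log p)^3)$ such ideals. By (C2), only $O(\sqrt\Delta/(\log p)^2)$ cells contain a vector $\gamma$ as in (2). By \eqref{eq:basis}, each cell has $O(Y/\sqrt\Delta)$ vectors with $\|\alpha\|^2\leq2Y$. This proves the claim.

Hence $-\ell$ is a square modulo $p$ for all but $O(Y/(\log p)^2)$ of the split primes $\ell\leq Y$. This contradicts Lemma~\ref{lem:primes}(ii).

\smallskip\noindent\emph{Case 2: $\Delta<p^\delta$.}
Now $p\nmid D$. We take $R=p^{1/10}$, so that $Y=p^{9/5}$ and there are $O(p^{17/10}\log p)$ exceptions. If $e=6$, all the other primes satisfy (1), which again contradicts Lemma~\ref{lem:primes}(ii).

So $e\neq6$, and all the other primes satisfy (2). Consider one of them. Since $|\varepsilon Q(\gamma)+k^2D|\leq2R^2\Delta<p$, we have $\varepsilon Q(\gamma)=-k^2D$. Put $\langle\alpha,\gamma\rangle=Q(\alpha+\gamma)-Q(\alpha)-Q(\gamma)$. As $Q$ has discriminant $D$,
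$$\langle\alpha,\gamma\rangle^2=D\det(\alpha,\gamma)^2+4Q(\alpha)Q(\gamma)=k^2D(a^2-4\ell).$$
Now $a^2-4\ell<0$, so $K=\Q(\sqrt{a^2-4\ell})$ is imaginary. Moreover, a root of $t^2-at+\ell$ is an element of $\OK$ of norm $\ell$, so $\fl$ is principal.

By Lemma~\ref{lem:primes}(ii) there is at least one such prime. Thus $K$ is imaginary, and by hypothesis it has a non-trivial ideal class. There are $O(p)$ primes of norm at most $Y$ that have degree two or lie above $p$. So this class contains $O(p^{17/10}\log p)$ primes of norm at most $Y$. By Theorem~\ref{linnik} it contains $\gg p^{7/4}/\log p$ of them, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) is Proposition~\ref{propA}. If $C$ is large enough, the inequality in (b) implies that $p$ is large and that $\sqrt\Delta\leq p/(\log p)^{13}$. Part (b) then follows from Propositions~\ref{propB} and~\ref{propC}.
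\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:isog} and~\ref{cor:twist}]
The first corollary is immediate. For the second, note that $X^D(p)$ becomes isomorphic to $X_0(p)$ over $K$. A point of its Brauer--Manin set over $\Q$ gives an adelic point $y$ of $X_0(p)$ over $K$, with $y_v'=w_py_v$ for all finite $v$. The pairing of $y$ with a Brauer class over $K$ equals the pairing of the original point with the corestriction of that class. Hence $y\in X_0(p)\BM=\{0,\infty\}$. But then $y_v'=y_v$, whereas $w_p$ exchanges the two cusps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abramovich} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem{AKMNOV} N.~Ad\v zaga, T.~Keller, P.~Michaud-Jacobs, F.~Najman, E.~Ozman and B.~Vukorepa, \emph{Computing quadratic points on modular curves $X_0(N)$}, Math. Comp. 93 (2024), 1371--1397.

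\bibitem{banwait} B.~S. Banwait, \emph{Explicit isogenies of prime degree over quadratic fields}, arXiv:2101.02673.

\bibitem{BDexplicit} B.~S. Banwait and M.~Derickx, \emph{Explicit isogenies of prime degree over number fields}, arXiv:2203.06009.

\bibitem{BDuniform} B.~S. Banwait and M.~Derickx, \emph{Towards strong uniformity for isogenies of prime degree}, arXiv:2302.08350.

\bibitem{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990), 543--618.

\bibitem{david} A.~David, \emph{Caract\`ere d'isog\'enie et crit\`eres d'irr\'eductibilit\'e}, arXiv:1103.3892.

\bibitem{kamienny} S.~Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992), 221--229.

\bibitem{KM} M.~A. Kenku and F.~Momose, \emph{Automorphism groups of the modular curves $X_0(N)$}, Compositio Math. 65 (1988), 51--80.

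\bibitem{KL} V.~A. Kolyvagin and D.~Yu. Logach\"ev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Algebra i Analiz 1 (1989), 171--196.

\bibitem{LV} E.~Larson and D.~Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu 13 (2014), 517--559.

\bibitem{liu} B.~Liu, \emph{Improved zero-free half-planes for the quasi-Riemann hypothesis}, arXiv:2610.12234.

\bibitem{eisenstein} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem{mazur} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem{merel} L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{momose} F.~Momose, \emph{Isogenies of prime degree over number fields}, Compositio Math. 97 (1995), 329--348.

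\bibitem{MM} M.~R. Murty and V.~K. Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. 133 (1991), 447--475.

\bibitem{qrh} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{ozman} E.~Ozman, \emph{Points on quadratic twists of $X_0(N)$}, Acta Arith. 152 (2012), 323--348.

\bibitem{parent} P.~Parent, \emph{Heights on square of modular curves}, with an appendix by P.~Autissier, arXiv:1606.09553.

\bibitem{ribet} K.~A. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975), 555--562.

\bibitem{shiu} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{stoll} M.~Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory 1 (2007), 349--391.

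\bibitem{TZ} J.~Thorner and A.~Zaman, \emph{A unified and improved Chebotarev density theorem}, Algebra Number Theory 13 (2019), 1039--1068.

\bibitem{turcas} G.~C. \c Turca\c s, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem{weiss} A.~Weiss, \emph{The least prime ideal}, J. Reine Angew. Math. 338 (1983), 56--94.

\end{thebibliography}

\end{document}
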